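\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sn}{\mathbb{S}^n}
\newcommand{\tN}{\widetilde N}
\newcommand{\sub}{\subseteq}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\mult}{\operatorname{mult}}

\begin{document}

\title{A Picard theorem in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a Riemannian $n$-manifold, open or closed, receives a non-constant $K$-quasiregular map from $\R^n$, then its Betti number in degree $n-2$ is bounded in terms of $n$ and $K$. In dimension four it follows that all Betti numbers are bounded. The proof rests on a Margulis lemma for quasiregular maps whose constant does not depend on the target.
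\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A Riemann surface that receives a non-constant holomorphic map from $\mathbb C$ is a sphere, a plane, a punctured plane, or a torus. In this form Picard's theorem says that the target of an entire map has little topology. In higher dimensions this principle has been established in two separate settings. One goes back to Rickman and concerns the ends of an open manifold. The other goes back to Bonk and Heinonen and concerns the cohomology of a closed manifold. It is natural to ask whether the cohomology of an \emph{arbitrary} target is bounded, which would contain both statements. In this paper we prove this in dimension four, and in degree $n-2$ in every dimension $n$. We begin with the relevant definitions.

All manifolds are smooth, connected, oriented, Riemannian, and without boundary. They need not be complete, and nothing is assumed about their geometry. Let $N$ be an $n$-manifold, $n\ge 2$, let $G\sub\R^n$ be a domain, and let $K\ge1$. A continuous and non-constant map $f\colon G\to N$ is \emph{$K$-quasiregular} if it is of class $W^{1,n}_{loc}$ and
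$$\|Df\|^n\le KJ_f$$
almost everywhere, where $J_f=\det Df$. If such a map exists with $G=\R^n$, then $N$ is called \emph{$K$-quasiregularly elliptic}. Cohomology is taken with real coefficients, and $b_k(N)=\dim H^k(N)$. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $N$ be a $K$-quasiregularly elliptic $n$-manifold, $n\ge3$. Then
$$b_{n-2}(N)\le q_1,$$
where $q_1=q_1(n,K)<\infty$.
\end{theorem}

Rickman \cite{Ri1} proved that a $K$-quasiregular map $\R^n\to\sn$ omits at most $q_0(n,K)$ points. Bonk and Poggi-Corradini \cite{BP} gave a short proof, which is our starting point. Holopainen and Rickman \cite{HR1,HR2} removed the dependence on the spherical metric and bounded the number of ends of any $K$-quasiregularly elliptic manifold. This is a statement about cohomology in degree $n-1$, and for $n\ge 3$ the bound has to depend on $K$ \cite{Ri2,DP}. Pankka and Rajala \cite{PR}, extending a theorem of Varopoulos, showed that finitely generated subgroups of $\pi_1(N)$ have polynomial growth of order at most $n$. In particular, $b_1(N)\le n$. For closed $N$, all Betti numbers were bounded by Bonk and Heinonen \cite{BH}. Prywes \cite{Pr} obtained the sharp bound $b_k(N)\le\binom nk$, and Heikkil\"a and Pankka \cite{HP} embedded $H^*(N)$ in the exterior algebra of $\R^n$.

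The proofs for closed manifolds use that cohomology classes are represented by bounded forms. On an open manifold there is no such control near infinity. As far as we know, not even the finiteness of $b_k(N)$ was known for any $2\le k\le n-2$; see \cite{MP,PRW} for accounts of the open case. In dimension four Theorem~\ref{thm:main} supplies the only missing degree.

\begin{corollary}\label{cor:four}
Every $K$-quasiregularly elliptic $4$-manifold $N$, open or closed, satisfies $\dim H^*(N)\le C(K)<\infty$.
\end{corollary}

By Alexander duality, Theorem~\ref{thm:main} also restricts omitted sets. The theorem of Holopainen and Rickman bounds the number of components of such a set. We can now bound the number of its loops.

\begin{corollary}\label{cor:omit}
Let $E\sub\sn$, $n\ge3$, be compact, and suppose that $\sn\setminus E$ is $K$-quasiregularly elliptic for some Riemannian metric. Then the \v Cech cohomology of $E$ satisfies $\dim\check H^1(E)\le q_1(n,K)$.
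\end{corollary}

For example, let $N$ be the complement of $q$ parallel lines in $\R^n$, $n\ge4$. This manifold is simply connected and has one end, so the earlier results do not apply to it. For $q=1$ it is diffeomorphic to $\mathbb S^{n-2}\times\R^2$, which is quasiregularly elliptic. For $q>q_1(n,K)$ it carries no $K$-quasiregularly elliptic metric. The complement of a Hawaiian earring or of a Sierpi\'nski carpet carries no such metric for any $K$.

The main ingredient of the proof leads to a local theorem of independent interest. Recall that the \emph{Hirsch length} of a finitely generated virtually nilpotent group is the number of infinite factors in a subnormal series whose factors are finite or cyclic.

\begin{theorem}[Margulis lemma for quasiregular maps]\label{thm:marg}
There exists $\varepsilon=\varepsilon(n,K)>0$ with the following property. If $f\colon B(0,1)\to N$ is a $K$-quasiregular map from the unit ball of $\R^n$ into any $n$-manifold, then the image of
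$$\pi_1\big(f(B(0,\varepsilon))\big)\to\pi_1(N)$$
is a finitely generated virtually nilpotent group of Hirsch length at most $n$.
\end{theorem}

Small flat tori show that the bound $n$ is attained. If $N$ is complete with sectional curvature in $[-1,1]$, then its exponential maps are $K(n)$-quasiregular on the unit ball, and we recover the virtual nilpotency in the classical Margulis lemma. In Theorem~\ref{thm:marg} no curvature bound is needed, and $f$ may branch.

Our argument bounds $b_{n-1}(N)$ at the same time, so it does not assume the Rickman-Picard theorem. It leaves two questions open. For $2\le k\le n-3$ we only bound the part of $H^k(N)$ that comes from compactly supported forms (Lemma~\ref{lem:prywes}). We also do not decide whether $q_1$ has to depend on $K$ when $n\ge4$.

The proof of Theorem~\ref{thm:main} uses only standard facts about quasiregular maps, Sobolev functions, and differential forms. For Theorem~\ref{thm:marg} we also need the structure theory of approximate groups \cite{BGT,TT}.

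\section{Synopsis}\label{sec:syn}

We first describe the plan of the proof. Let $f\colon\R^n\to N$ be $K$-quasiregular. By Poincar\'e duality we have to bound the dimension of the compactly supported cohomology $H^2_c(N)$. The image of $H_c^2(N)\to H^2(N)$ can be handled by the method of Prywes. The difficulty lies in the kernel.

A class in the kernel is represented by $d\theta$, where the $1$-form $\theta$ is closed outside a relatively compact domain $U$. The class vanishes if $\theta$ is exact near the boundary of some relatively compact open set $W\supseteq U$. So we look for a set $W$ whose boundary detects only a bounded number of closed $1$-forms on $N\setminus\overline U$. We will cover $\partial W$ by a bounded number of ``small'' continua, and show that a small continuum detects at most $n$ forms.

The metric of $N$ is of no use for saying what small means. Instead we measure how much the fibers of $f$ change. Let $i(x,f)$ be the local index of $f$. For a function $u$ and a set $E$ in the domain of $f$ we put
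$$f_*u(y)=\sum_{x\in f^{-1}(y)}i(x,f)u(x),\qquad \mult(y,E)=f_*1_E(y).$$
If $B=B(a,r)$ is an open Euclidean ball, then $sB=B(a,sr)$. We fix $\psi\in C_c^\infty(B(0,2))$ with $0\le\psi\le1$, $\psi=1$ on $B(0,1)$, and $|\nabla\psi|\le2$, and we define
$$\psi_B(x)=r\,\psi\Big(\frac{x-a}r\Big),\qquad h_B=(f_*\psi_B^n)^{1/n}.$$
Then $|\nabla\psi_B|\le2$ and
\begin{equation}\label{eq:hmult}
r^n\mult(y,B)\le h_B(y)^n\le r^n\mult(y,2B).
\end{equation}

The key observation is that the gradients of all the functions $h_B$, for balls $B$ of all sizes in a given region, are dominated by a \emph{single} function in $L^n(N)$. Hence there are spheres on whose images all these functions are nearly constant at once. We can therefore fix such a sphere first, and afterwards search for a ball on which $f$ has a doubling property. For the search we use a pointwise variant of Rickman's Hunting Lemma (compare \cite[Lemma~2.1]{BP}).

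\begin{lemma}[Hunting Lemma]\label{lem:hunt}
There is a constant $\Lambda=\Lambda(n)\ge1$ with the following property. If $f\colon32B\to N$ is quasiregular and $h_B(y)>0$, then there exists a ball $B'$ with $32B'\sub32B$ such that
$$h_{B'}(y)\ge h_B(y)\quad\text{and}\quad h_{8B'}(y)\le\Lambda h_{B'}(y).$$
\end{lemma}

In Section~\ref{sec:spheres} we carry out the same construction on the universal cover and obtain a pseudometric that is invariant under deck transformations. In Section~\ref{sec:marg} we prove Lemma~\ref{lem:hunt} and use it to show that, at a suitable scale, orbits grow at most like $\mathbb Z^n$ in this pseudometric. This gives the statement on small continua, and Theorem~\ref{thm:marg}.

In Section~\ref{sec:proof} we apply this with $N\setminus\overline U$ as the target. For that we need balls of definite relative size whose images avoid $\overline U$. They come from a second hunt, together with the fact that $f^{-1}(U)$ has no bounded components if $U$ supports a non-trivial cohomology class.

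Several of the tools are classical. Push-forwards of cut-off functions underlie the capacity inequalities for quasiregular maps (see \cite{HKM,Ri3}), and oscillation estimates on spheres go back to Gehring. Our pseudometric is reminiscent of the equivariant embeddings into function spaces in \cite{BCG}. Bounding a first Betti number by counting orbit points is an idea of Gromov \cite{Gr}, and the passage from such a count to a Margulis lemma is due to Breuillard, Green, and Tao \cite{BGT}.

\section{Push-forwards and small spheres}\label{sec:spheres}

In this section and the next, $G\sub\R^n$ is a bounded open set and $f\colon G\to N$ is $K$-quasiregular on each component of $G$. We write $X\lesssim Y$ if $X\le CY$ with $C=C(n,K)$. We use $|E|$ both for Lebesgue measure and for the cardinality of a subset of a group. A subset of a manifold is called \emph{bounded} if its closure is compact.

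We take the following facts for granted; see \cite[Chapters I and II]{Ri3} and \cite[Chapter~14]{HKM}. They are local, so they pass to manifold targets by means of charts (see also \cite{Ka}).

\begin{itemize}
\item[(i)] The map $f$ is open and discrete, and $J_f>0$ almost everywhere. Images and preimages of null sets are null sets, and $\int_G uJ_f=\int_Nf_*u$ for Borel functions $u\ge0$.
\item[(ii)] If $v\in W^{1,n}_{loc}(N)$ is continuous, then $v\circ f\in W^{1,n}_{loc}(G)$ and the chain rule holds.
\item[(iii)] If $u\in C_c^\infty(G)$, then $f_*u$ is a continuous function in $W^{1,n}(N)$ with compact support, and $|\nabla f_*u|\le f_*(|\nabla u|\,\|(Df)^{-1}\|)$ almost everywhere \cite[Lemmas 14.30 and 14.31]{HKM}.
\end{itemize}
Since $f$ is open, $\partial f(\Delta)\sub f(\partial\Delta)$ for every ball $\Delta$ with $\overline\Delta\sub G$. We will use this repeatedly.

Let $u\in C_c^\infty(G)$ be non-negative. By (iii) and H\"older's inequality,
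$$|\nabla f_*u^n|\le n\,(f_*u^n)^{(n-1)/n}\big(f_*(|\nabla u|^n\|(Df)^{-1}\|^n)\big)^{1/n}.$$
We differentiate $(f_*u^n+\epsilon)^{1/n}$ and let $\epsilon\to0$. It follows that $w=(f_*u^n)^{1/n}$ lies in $W^{1,n}(N)$ and satisfies
\begin{equation}\label{eq:point}
|\nabla w|^n\le f_*(|\nabla u|^n\|(Df)^{-1}\|^n).
\end{equation}
The distortion inequality implies $\|(Df)^{-1}\|^nJ_f\le K^{n-1}$, and so
\begin{equation}\label{eq:energy}
\int_N|\nabla w|^n\le K^{n-1}\int_G|\nabla u|^n.
\end{equation}
For the same reason, the function $\lambda_G=\big(f_*(1_G\|(Df)^{-1}\|^n)\big)^{1/n}$ satisfies
\begin{equation}\label{eq:lambda}
\int_N\lambda_G^n\le K^{n-1}|G|.
\end{equation}

Let $\pi\colon\tN\to N$ be the universal cover and $\Gamma$ its deck group. We regard functions on $N$ as $\Gamma$-invariant functions on $\tN$. The letter $F$ always denotes a lift to $\tN$ of the restriction of $f$ to a ball; such a lift is $K$-quasiregular. For a ball $B$ with $2B\sub G$ and a lift $F$ on $2B$ we set $\varphi_B=(F_*\psi_B^n)^{1/n}$. This function vanishes outside $F(2B)$, and
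\begin{equation}\label{eq:norm}
h_B(y)^n=\sum_{\gamma\in\Gamma}\varphi_B(\gamma y)^n,\qquad y\in\tN.
\end{equation}
For $y,z\in\tN$ we now define
$$v_{B,z}(y)=\Big(\sum_{\gamma\in\Gamma}|\varphi_B(\gamma y)-\varphi_B(\gamma z)|^n\Big)^{1/n},\qquad d_G(y,z)=\sup_{2B\sub G}v_{B,z}(y).$$
These expressions do not depend on the choice of the lifts. The function $d_G$ is a $\Gamma$-invariant pseudometric on $\tN$ with values in $[0,\infty]$, and $d_{G'}\le d_G$ if $G'\sub G$. We denote the corresponding diameter by $\diam_G$. By \eqref{eq:norm},
\begin{equation}\label{eq:lip}
|h_B(y)-h_B(z)|\le d_G(y,z)\quad\text{whenever }2B\sub G.
\end{equation}

\begin{lemma}[Common gradient bound]\label{lem:grad}
If $2B\sub G$ and $z\in\tN$, then $h_B$ and $v_{B,z}$ are continuous functions in $W^{1,n}_{loc}(\tN)$. Their gradients are bounded by $2\lambda_G$ almost everywhere.
\end{lemma}

\begin{proof}
We apply \eqref{eq:point} to $F$ and $\psi_B$ and sum over an orbit. This gives
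$$\sum_{\gamma\in\Gamma}|\nabla(\varphi_B\circ\gamma)|^n\le f_*(|\nabla\psi_B|^n\|(Df)^{-1}\|^n)\le2^n\lambda_G^n.$$
On a bounded subset of $\tN$ all but finitely many of the functions $\varphi_B\circ\gamma$ vanish. Both $h_B$ and $v_{B,z}$ are $1$-Lipschitz functions of the vector $(\varphi_B\circ\gamma)_{\gamma\in\Gamma}\in\ell^n(\Gamma)$, and the claim follows.
\end{proof}

Let $2B\sub G$ and $0<t\le1$. We say that a sphere $\Sigma\sub B$ is \emph{$t$-small for $(B,G)$} if
$$\diam_GF(\Sigma)\le t\min_{f(\Sigma)}h_B.$$
To find such spheres we use the Sobolev embedding on spheres. If $v$ is a continuous function in $W^{1,n}_{loc}$, then for almost every radius $s$ a sphere $\Sigma=\partial B(p,s)$ in its domain satisfies
\begin{equation}\label{eq:osc}
\max_\Sigma v-\min_\Sigma v\le C(n)\Big(s\int_\Sigma|\nabla v|^n\Big)^{1/n}.
\end{equation}

\begin{lemma}[Existence of small spheres]\label{lem:sphere}
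Let $B$ be a ball of radius $r$ with $2B\sub G$. There is an absolutely continuous measure $\nu$ on $B$ with
$$\nu(B)\le K^n|G|/r^n$$
that has the following property. If $0<t\le1$ and the annulus $R=\{s_1<|x-p|<s_2\}\sub B$ satisfies
$$\nu(R)\le c_0t^n\log(s_2/s_1),$$
then $\partial B(p,s)$ is $t$-small for $(B,G)$ for some $s\in(s_1,s_2)$. Here $c_0=c_0(n)>0$.
\end{lemma}

In particular, such a sphere exists as soon as $s_2/s_1$ exceeds a constant that depends only on $n$, $K$, $t$, and an upper bound for $|G|/r^n$.

\begin{proof}
By \eqref{eq:hmult} we have $h_B\circ f\ge r$ on $B$. We define
$$\rho=\frac{\lambda_G\circ f}{h_B\circ f}\,\|Df\|\quad\text{on }B,\qquad d\nu=\rho^n\,dx.$$
A change of variables, together with \eqref{eq:hmult} and \eqref{eq:lambda}, gives
$$\nu(B)\le K\int_N\frac{\lambda_G(y)^n}{h_B(y)^n}\mult(y,B)\,dy\le\frac K{r^n}\int_N\lambda_G^n\le\frac{K^n|G|}{r^n}.$$

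Let $\mathcal V$ be the countable family of functions $v_{B',z}\circ F$, where $B'$ has rational center and radius, $2B'\sub G$, and $z$ lies in a fixed countable dense subset of $\tN$. By continuity in $B'$ and $z$, the number $\diam_GF(\Sigma)$ is the supremum of the oscillations on $\Sigma$ of the functions in $\mathcal V$. By Lemma~\ref{lem:grad} and (ii), almost everywhere on $B$ we have
$$|\nabla\log(h_B\circ f)|\le2\rho,\qquad|\nabla v|\le2\rho\cdot(h_B\circ f)\quad\text{for }v\in\mathcal V.$$
For $\Sigma=\partial B(p,s)$ put $\kappa(s)=2C(n)(s\int_\Sigma\rho^n)^{1/n}$. Then \eqref{eq:osc} shows that for almost every $s\in(s_1,s_2)$,
$$\diam_GF(\Sigma)\le\kappa(s)\max_{f(\Sigma)}h_B\le\kappa(s)e^{\kappa(s)}\min_{f(\Sigma)}h_B.$$
Finally, $\int_{s_1}^{s_2}\kappa(s)^n\,ds/s=(2C(n))^n\nu(R)$. If $c_0=(4C(n))^{-n}$, then $\kappa\le t/2$ on a set of positive measure, and on this set $\kappa e^\kappa\le t$.
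\end{proof}

The exponent $n$ in the next lemma is the source of the sharp bound in Theorem~\ref{thm:marg}.

\begin{lemma}[Covering lemma]\label{lem:cover}
Let $16B\sub G$ and $0<t\le1$. Then $2B$ can be covered by $\lesssim t^{-n}$ balls $\Delta$ such that $\overline\Delta\sub8B$ and $\partial\Delta$ is $t$-small for $(8B,16B)$.
\end{lemma}

\begin{proof}
After scaling we may assume that $B$ has radius $1$. Let $\nu$ be the measure that Lemma~\ref{lem:sphere} gives for the pair $(8B,16B)$, extended by zero to $\R^n$. Then $\nu(\R^n)\lesssim1$. Put $\tau=c_0t^n\log2$.

For $j\ge0$ we choose a maximal $2^{-j-1}$-separated subset of $2B$. The balls of radius $2^{-j-1}$ centered at its points form \emph{generation $j$}. They cover $2B$. Such a ball $\Delta$ satisfies $8\Delta\sub6B$. We call it \emph{bad} if both annuli $2\Delta\setminus\overline\Delta$ and $8\Delta\setminus\overline{4\Delta}$ have $\nu$-measure greater than $\tau$, and \emph{good} otherwise. By Lemma~\ref{lem:sphere}, a good ball can be enlarged to a ball of the required type. By absolute continuity, all balls of sufficiently high generation are good.

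We keep the good balls of generation $0$, and those good balls of later generations that meet a bad ball of the preceding generation. These balls cover $2B$. Indeed, given $x\in2B$, choose in each generation a ball containing $x$; the first good one is kept. Each bad ball meets $\lesssim1$ balls of the next generation. So it is enough to show that there are $\lesssim1/\tau$ bad balls.

For this we use the $3^n$ shifted dyadic systems
$$\{2^{-j}([0,1)^n+k+(-1)^j\xi):j\in\mathbb Z,\ k\in\mathbb Z^n\},\qquad\xi\in\{0,\tfrac13,\tfrac23\}^n.$$
It is well known that a ball of radius $s$ lies in a cube of side at most $12s$ from one of them. Let $\Delta$ be a bad ball of radius $s$, and choose such a cube $Q\supseteq8\Delta$ of side at most $96s$. We divide $Q$ into $M=M(n)$ congruent dyadic subcubes of diameter less than $s$. Call a cube \emph{heavy} if its $\nu$-measure exceeds $\tau/M$, and a \emph{fork} if it has at least two heavy children.

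Each of the two annuli of $\Delta$ meets a heavy subcube of $Q$, and no subcube meets both. The smallest cube of the system that contains these two subcubes is a fork. It lies in $Q$, and its side is comparable to $s$. Hence a given fork arises from $\lesssim1$ bad balls.

In each system, the heavy cubes of side at most $48$ form a finite forest under inclusion. Its leaves are disjoint, so there are at most $M\nu(\R^n)/\tau$ of them. A finite forest has no more forks than leaves, and the lemma follows.
\end{proof}

\section{Small continua and the Margulis lemma}\label{sec:marg}

We start with the proof of the Hunting Lemma.

\begin{proof}[Proof of Lemma~\ref{lem:hunt}]
Let $r$ be the radius of $B$. We cover $16B$ by $M=M(n)$ balls $B_i$ of radius $r/2$ with centers in $16B$, and set $\Lambda=16M^{1/n}$. By \eqref{eq:hmult},
$$h_{8B}(y)^n\le(8r)^n\sum_i\mult(y,B_i)\le\Lambda^n\max_ih_{B_i}(y)^n.$$
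So either $B'=B$ has the required properties, or $h_{B_i}(y)>h_B(y)$ for some $i$. In the second case $\overline{32B_i}\sub32B$, and we repeat the step with $B_i$ in place of $B$.

After the first step everything takes place in a fixed compact subset of $32B$, on which $y$ has finite multiplicity. If the process did not stop, then the radii would tend to $0$, and by \eqref{eq:hmult} so would the values at $y$. This is impossible, because these values increase.
\end{proof}

For a bounded set $Y\sub\tN$ we let
$$S(Y)=\{\gamma\in\Gamma:\gamma Y\cap Y\ne\emptyset\}.$$
This is a finite symmetric set. We denote the group that it generates by $\Gamma(Y)$.

\begin{lemma}[Overlaps are seen on the boundary]\label{lem:meet}
Suppose that $\tN$ is not compact. If $V\sub\tN$ is a bounded domain and $Y$ is a continuum containing $\partial V$, then $S(V)\sub S(Y)$.
\end{lemma}

\begin{proof}
Suppose that $\gamma V\cap V\ne\emptyset$, but $\gamma Y\cap Y=\emptyset$. Then $Y$ misses $\partial(\gamma V)$, so it either lies in $\gamma V$ or misses $\gamma\overline V$. Similarly, $\gamma Y$ either lies in $V$ or misses $\overline V$. If $Y\sub\gamma V$ and $\gamma Y\sub V$, then the bounded open set $V\cup\gamma V$ has empty boundary, which is impossible.

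After replacing $\gamma$ by $\gamma^{-1}$ if necessary, we may thus assume that $Y$ misses $\gamma\overline V$. The connected set $\gamma\overline V$ then meets $V$ and misses $\partial V$, and so $\gamma\overline V\sub V$. Since $\gamma$ preserves volume, the open set $V\setminus\gamma\overline V$ is empty. Hence $V$ is both open and compact, which is again impossible.
\end{proof}

\begin{lemma}[Growth estimate]\label{lem:growth}
Let $L\in\mathbb N$ and $t=1/((4\Lambda+16)L)$. Suppose that $32B\sub G$, that $Y\sub\tN$ is a continuum, and that for some $y\in Y$ we have $h_B(y)>0$ and
\begin{equation}\label{eq:small}
\diam_GY\le t\,h_B(y).
\end{equation}
If $\Gamma(Y)$ is infinite, then there is a finite symmetric set $P\sub\Gamma$ with $S(Y)\sub P$ and
$$|P^L|\lesssim L^n|P|.$$
\end{lemma}

Here $P^L$ is the set of all products of $L$ elements of $P$.

\begin{proof}
By Lemma~\ref{lem:hunt} we may assume that $h_{8B}(y)\le\Lambda H$, where $H=h_B(y)$. Indeed, replacing $B$ by $B'$ preserves the hypotheses. Let $d=d_{16B}\le d_G$, let $F$ be a lift of $f$ on $16B$, and use this lift to define $\varphi_B$. We put
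\begin{gather*}
P=\{\gamma:d(y,\gamma y)\le H/(2L)\},\qquad Q=\{\gamma:d(y,\gamma y)\le H/2\},\\
E=\{\gamma:\gamma y\in F(2B)\}.
\end{gather*}
The set $P$ is symmetric, $P^L\sub Q$, and $E$ is finite. If $\gamma\in S(Y)$, then $d(y,\gamma y)\le2tH$, and so $S(Y)\sub P$. We will prove that
\begin{equation}\label{eq:two}
|Q|\le2|E|\quad\text{and}\quad|E|\lesssim L^n|P|.
\end{equation}
The first inequality shows that $P$ is finite, and the two together give the lemma.

Let $\gamma\in Q$. Since $\varphi_B(g\gamma y)=0$ for $g\gamma\notin E$, we have
$$\sum_{g:\ g\gamma\notin E}\varphi_B(gy)^n\le d(y,\gamma y)^n\le H^n/2.$$
By \eqref{eq:norm}, the sum over the remaining $g\in\Gamma$ is at least $H^n/2$. Summation over $\gamma\in Q$ gives
$$\tfrac12H^n|Q|\le\sum_{g\in\Gamma}\varphi_B(gy)^n\,|\{\gamma:g\gamma\in E\}|=H^n|E|.$$
This is the first inequality in \eqref{eq:two}.

For the second, we cover $2B$ by $\lesssim t^{-n}\lesssim L^n$ balls as in Lemma~\ref{lem:cover}. Let $\Delta$ be one of them, and put $V=F(\Delta)$ and $\Sigma=\partial\Delta$. It suffices to show that the set $E_\Delta=\{g:gy\in V\}$ lies in a left translate of $P$. We may assume that it is not empty.

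Since $E_\Delta$ is finite and $S(Y)$ generates an infinite group, there are $g_0\in E_\Delta$ and $\sigma\in S(Y)$ with $g_0\sigma\notin E_\Delta$. The continuum $g_0(Y\cup\sigma Y)$ contains $p=g_0y\in V$ and a point outside $V$. So it contains a point $z\in\partial V\sub F(\Sigma)$, and $d(p,z)\le2tH$. By \eqref{eq:lip} we have $h_{8B}(z)\le(\Lambda+2)H$. As $\Sigma$ is $t$-small for $(8B,16B)$, the $d$-diameter of $F(\Sigma)$ is at most $(\Lambda+2)tH$. Therefore
\begin{equation}\label{eq:near}
d(p,z')\le(\Lambda+4)tH\quad\text{for all }z'\in F(\Sigma).
\end{equation}

Now let $g\in E_\Delta$ and $\gamma=gg_0^{-1}$. Then $\gamma p=gy\in V\cap\gamma V$. The manifold $\tN$ is not compact, because $\Gamma$ is infinite. By Lemma~\ref{lem:meet} the sets $F(\Sigma)$ and $\gamma F(\Sigma)$ intersect, and \eqref{eq:near} yields
$$d(g_0y,gy)=d(p,\gamma p)\le(2\Lambda+8)tH=H/(2L).$$
Hence $g\in g_0P$, as desired.
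\end{proof}

We combine this estimate with the following theorem on groups.

\begin{theorem}[Breuillard-Green-Tao, Tessera-Tointon]\label{thm:groups}
For each $n\in\mathbb N$ there are $c>0$ and $L_0\in\mathbb N$ with the following property. If a group is generated by a finite symmetric set $P$ containing the identity, and $|P^L|\le cL^{n+1}|P|$ for some integer $L\ge L_0$, then the group is virtually nilpotent of Hirsch length at most $n$.
\end{theorem}

Virtual nilpotency, with Hirsch length $O(n)$, follows from \cite[Corollary~11.5]{BGT}. The bound $n$ is contained in the sharp polynomial-volume theorem of \cite[Section~1.2]{TT}. Theorem~\ref{thm:groups} enters only in part (b) of the next statement, and only part (a) is needed for Theorem~\ref{thm:main}.

\begin{corollary}[Small continua]\label{cor:small}
There exists $t_0=t_0(n,K)\in(0,1)$ with the following property. Suppose that $32B\sub G$, that $Y\sub\tN$ is a continuum, and that $\diam_GY\le t_0h_B(y)$ for some $y\in Y$ with $h_B(y)>0$. Then:
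\begin{itemize}
\item[(a)] the homomorphisms $\Gamma\to\R$ that vanish on $S(Y)$ form a subspace of codimension at most $n$ in $\operatorname{Hom}(\Gamma,\R)$;
\item[(b)] the group $\Gamma(Y)$ is virtually nilpotent of Hirsch length at most $n$.
\end{itemize}
\end{corollary}

\begin{proof}
Both claims are trivial if $\Gamma(Y)$ is finite. Otherwise we take $t_0=1/((4\Lambda+16)L)$, where $L=L(n,K)$ is large, and let $P$ be the set from Lemma~\ref{lem:growth}. Then Theorem~\ref{thm:groups} applies to the group generated by $P$. Since $\Gamma(Y)$ is a subgroup of it, (b) follows.

If (a) fails, then there is a homomorphism $\chi\colon\Gamma\to\R^{n+1}$ such that $\chi(P)$ spans $\R^{n+1}$. Choose $g_0,\dots,g_n\in P$ that maximize $|\det(\chi(g_0),\dots,\chi(g_n))|$. By Cramer's rule, the coordinates of the elements of $\chi(P)$ in the basis $\chi(g_0),\dots,\chi(g_n)$ lie in $[-1,1]$. Hence the sets
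$$g_0^{3j_0}\cdots g_n^{3j_n}P,\qquad j_i\in\mathbb Z,\quad0\le j_i<L/(3n+3),$$
are pairwise disjoint. They lie in $P^L$, and so $|P^L|\ge(L/(3n+3))^{n+1}|P|$. For large $L$ this contradicts Lemma~\ref{lem:growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:marg}]
We may assume that $\Gamma$ is infinite. Let $G=B(0,1)$ and $B=B(0,1/32)$. If $\varepsilon=\varepsilon(n,K)$ is small enough, then Lemma~\ref{lem:sphere} gives a ball $\Delta$ with $B(0,\varepsilon)\sub\Delta\sub B$ whose boundary is $t_0$-small for $(B,G)$.

Let $V=F(\Delta)$. A loop in $f(\Delta)$ lifts to a path in $\bigcup_\gamma\gamma V$, and this path is covered by a finite chain of overlapping translates of $V$. So the image of $\pi_1(f(\Delta))$ in $\pi_1(N)\cong\Gamma$ lies in $\Gamma(V)$. By Lemma~\ref{lem:meet} we have $\Gamma(V)\sub\Gamma(F(\partial\Delta))$, and Corollary~\ref{cor:small} applies to $Y=F(\partial\Delta)$. The class of finitely generated virtually nilpotent groups of Hirsch length at most $n$ is closed under taking subgroups, and the theorem follows.
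\end{proof}

\section{Proof of the Picard theorem in codimension two}\label{sec:proof}

From now on $n\ge3$ and $f\colon\R^n\to N$ is $K$-quasiregular. Forms on $N$ are smooth. We recall that the pull-back of a $k$-form $\alpha$, $1\le k\le n-1$, lies in $L^{n/k}_{loc}$ and satisfies $df^*\alpha=f^*d\alpha$ in the sense of distributions. We use Poincar\'e duality in the form $H^{n-k}(N)\cong H^k_c(N)^*$, which holds on every oriented manifold.

In Lemmas~\ref{lem:island}--\ref{lem:cut} we assume that $N$ is open.

\begin{lemma}[No islands]\label{lem:island}
Let $1\le k\le n-1$. If a bounded domain $U\sub N$ contains the support of a closed $k$-form $\alpha$ whose class in $H_c^k(N)$ is not zero, then $f^{-1}(U)$ has no bounded components.
\end{lemma}

\begin{proof}
Choose a closed $(n-k)$-form $\beta$ with $\int_N\alpha\wedge\beta=1$. If $V$ is a bounded component of $f^{-1}(U)$, then $f\colon V\to U$ is proper and has positive degree. So $\xi=1_Vf^*\alpha$ is a weakly closed form in $L^{n/k}(\R^n)$ with compact support, and
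$$\int\xi\wedge f^*\beta=\deg(f|V)>0.$$
Since $H_c^k(\R^n)=0$, every mollification of $\xi$ has a smooth primitive with compact support. Its integral against the weakly closed form $f^*\beta\in L^{n/(n-k)}_{loc}$ therefore vanishes. In the limit we obtain a contradiction.
\end{proof}

The next lemma is a form of the familiar fact that the omitted set has zero capacity.

\begin{lemma}\label{lem:enclose}
For each bounded set $U\sub N$ there exists $R>0$ such that every unbounded connected subset of $N$ that meets $U$ also meets $f(B(0,R))$.
\end{lemma}

\begin{proof}
Otherwise there are unbounded connected sets $E_j$ that miss $f(B(0,j))$ and contain points $y_j\in U$. Along a subsequence, $y_j\to y\in N$. Choose non-negative functions $u_j\in C_c^\infty(B(0,j))$ with $u_j=1$ on $B(0,1)$ and $\int|\nabla u_j|^n\to0$. The functions $w_j=(f_*u_j^n)^{1/n}$ vanish on $E_j$, and $\int_N|\nabla w_j|^n\to0$ by \eqref{eq:energy}.

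Fix a small annulus centered at $y$ in a chart. For large $j$ the set $E_j$ meets each of its concentric spheres. By \eqref{eq:osc}, $w_j\to0$ in $L^n$ on this annulus. The Poincar\'e inequality then shows that $w_j\to0$ in $L^n_{loc}(N)$. But $w_j\ge1$ on the open set $f(B(0,1))$.
\end{proof}

\begin{lemma}[Separation]\label{lem:sep}
There exists $\delta=\delta(n,K)\in(0,1)$ with the following property. Let $U\sub N$ be a bounded domain such that $f^{-1}(U)$ has no bounded components. Then there are a ball $B\sub\R^n$, of radius $r$ say, and a compact set $X\sub N$ such that $U\sub X$, $\partial X\sub f(\overline{2B})$, and
\begin{equation}\label{eq:sep}
f(B(x,\delta r))\cap\overline U=\emptyset\quad\text{for all }x\in\overline{2B}\cap f^{-1}(\partial X).
\end{equation}
\end{lemma}

\begin{proof}
Let $R$ be as in Lemma~\ref{lem:enclose}. If $B_0$ is a large enough ball centered at $0$, then by Lemma~\ref{lem:sphere} it contains a concentric sphere $\Sigma_0$ of radius greater than $R$ that is $\frac12$-small for $(B_0,32B_0)$. The image of the open ball bounded by $\Sigma_0$ is bounded, contains $f(B(0,R))$, and has its boundary in $f(\Sigma_0)$. Hence
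\begin{equation}\label{eq:wall}
\text{every unbounded connected set that meets $U$ meets $f(\Sigma_0)$.}
\end{equation}

We pick $y_0\in f(\Sigma_0)$ and apply Lemma~\ref{lem:hunt}. This gives a ball $B$ with $32B\sub32B_0$ such that $H:=h_B(y_0)\ge h_{B_0}(y_0)>0$ and $h_{8B}(y_0)\le\Lambda H$. Since $\diam_{32B_0}F(\Sigma_0)\le H/2$, it follows from \eqref{eq:lip} that
\begin{equation}\label{eq:onwall}
h_B\ge H/2\quad\text{and}\quad h_{8B}\le(\Lambda+1)H\quad\text{on }f(\Sigma_0).
\end{equation}

Let $\Omega$ be the union of the unbounded components of $N\setminus f(\overline{2B})$, and let $X=N\setminus\Omega$. All but finitely many components of $N\setminus f(\overline{2B})$ lie in any given neighborhood of the compact set $f(\overline{2B})$. So $X$ is compact, and $\partial X=\partial\Omega\sub f(\overline{2B})$. We have $h_B=0$ on $\Omega$. By \eqref{eq:onwall} the set $\Omega$ misses $f(\Sigma_0)$, and by \eqref{eq:wall} it misses $U$. Thus $U\sub X$.

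Let $t=1/(4\Lambda+4)$, and let $x$ be as in \eqref{eq:sep}. If $\delta=\delta(n,K)$ is small enough, then Lemma~\ref{lem:sphere} gives a ball $\Delta=B(x,s)$ with $\delta r<s<r$ whose boundary $\Sigma$ is $t$-small for $(8B,16B)$. The bounded open set $f(\Delta)$ contains a point of $\partial\Omega$, so it meets a component $\Omega'$ of $\Omega$. As $\Omega'$ is unbounded, $f(\Sigma)$ meets $\Omega'$ as well.

Suppose that \eqref{eq:sep} fails for $x$. Then the open set $f(\Delta)$ meets $U$. The components of $f^{-1}(U)$ are unbounded, and so $f(\Sigma)$ meets $U$. Now \eqref{eq:wall} applies to $f(\Sigma)\cup\Omega'$ and shows that $f(\Sigma)$ contains a point $z$ of $f(\Sigma_0)$. By \eqref{eq:onwall},
$$\diam_{16B}F(\Sigma)\le t\,h_{8B}(z)\le H/4.$$
Since $h_B(z)\ge H/2$, inequality \eqref{eq:lip} gives $h_B\ge H/4$ on $f(\Sigma)$. This is a contradiction, because $h_B=0$ on $\Omega'$.
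\end{proof}

\begin{lemma}[A boundary with little cohomology]\label{lem:cut}
There exists $q_2=q_2(n,K)$ with the following property. If $U$ is as in Lemma~\ref{lem:sep}, then there is a bounded open set $W\supseteq U$ with $\partial W\cap\overline U=\emptyset$ such that:
\begin{itemize}
\item[(a)] among the locally constant functions on $N\setminus\overline U$, those that vanish near $\partial W$ form a subspace of codimension at most $q_2$;
\item[(b)] among the closed $1$-forms on $N\setminus\overline U$, those that are exact near $\partial W$ form a subspace of codimension at most $q_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$, $r$, $X$, and $\delta$ be as in Lemma~\ref{lem:sep}. We put
$$Z=\overline{2B}\cap f^{-1}(\partial X),\qquad G=\bigcup_{x\in Z}B(x,\delta r)\sub3B.$$
Then $f(Z)=\partial X$ and $f(G)\sub N\setminus\overline U$. We now change the target. For each component $N'$ of $N\setminus\overline U$ that meets $f(G)$, we apply Sections~\ref{sec:spheres} and~\ref{sec:marg} to the map
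$$f\colon G'=G\cap f^{-1}(N')\to N'.$$
In the rest of the proof, lifts, deck transformations, and small spheres refer to the universal cover of $N'$.

For $x\in Z$ let $B_x=B(x,\delta r/32)$. Then $32B_x$ lies in one of the sets $G'$, and $|G'|\lesssim(\delta r/32)^n$. By Lemma~\ref{lem:sphere} there are a constant $\eta=\eta(n,K)>0$ and balls $\Delta_x$ with $B(x,\eta r)\sub\Delta_x\sub B_x$ whose boundaries are $(t_0/2)$-small for $(B_x,G')$. Choose a maximal $\eta r$-separated set $x_1,\dots,x_m$ in $Z$, and write $B_i=B_{x_i}$ and $\Delta_i=\Delta_{x_i}$. Then $m\lesssim1$, and the balls $\Delta_i$ cover $Z$. We define
$$W=X\cup\bigcup_{i=1}^mf(\Delta_i),\qquad T=\bigcup_{i=1}^mf(\partial\Delta_i).$$
The open sets $f(\Delta_i)$ cover $\partial X$. Hence $W$ is open and bounded, and $\partial W\sub T\sub N\setminus\overline U$. Since $T$ has at most $m$ components, (a) holds with $q_2\ge m$.

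For (b) we fix a component $N'$, with universal cover $\pi\colon\tN'\to N'$ and deck group $\Gamma$, and consider only indices with $B_i\sub G'$. Let $Y_i\sub\tN'$ be the image of $\partial\Delta_i$ under a lift of $f|B_i$. If $\theta$ is a closed $1$-form on $N'$, then $\pi^*\theta=du$ for a function $u$. The formula $u\circ\gamma=u+\chi_\theta(\gamma)$ defines a homomorphism $\chi_\theta\colon\Gamma\to\R$ that depends linearly on $\theta$.

For each ordered pair $(i,j)$ with $\pi(Y_i)\cap\pi(Y_j)\ne\emptyset$, including the pairs with $i=j$, choose $\gamma_{ij}\in\Gamma$ and a point $y\in Y_i\cap\gamma_{ij}Y_j$. The continuum $Y_{ij}=Y_i\cup\gamma_{ij}Y_j$ satisfies
$$\diam_{G'}Y_{ij}\le\frac{t_0}2\big(h_{B_i}(y)+h_{B_j}(y)\big)\le t_0\max\{h_{B_i}(y),h_{B_j}(y)\}.$$
So Corollary~\ref{cor:small}(a) applies to it, with $B_i$ or $B_j$ as the ball. It follows that the conditions
\begin{equation}\label{eq:cond}
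\chi_\theta=0\text{ on }S(Y_{ij}),\qquad\chi_\theta(\gamma_{ij})=0
\end{equation}
define a subspace of codimension at most $n+1$.

Suppose that $\theta$ satisfies \eqref{eq:cond} for all these pairs. If $Y_i\cap\gamma Y_j\ne\emptyset$, then $\gamma\gamma_{ij}^{-1}\in S(Y_{ij})$, and so $\chi_\theta(\gamma)=0$. Thus $\chi_\theta$ vanishes on $S(Y)$, where $Y=\bigcup_iY_i$. Since $Y$ is compact and $\Gamma$ acts properly discontinuously, $Y$ has a bounded open neighborhood $O$ with $S(O)=S(Y)$. Then $u|O$ descends to a primitive of $\theta$ on $\pi(O)$, which is a neighborhood of $T\cap N'$.

Over all components $N'$ there are at most $m^2$ pairs. Hence (b) holds with $q_2\ge(n+1)m^2$.
\end{proof}

It remains to treat the classes that can be represented with compact support. Here $N$ may be open or closed. The argument is that of Prywes \cite{Pr} (see also \cite{HP}), with minor changes for open targets.

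\begin{lemma}[Compactly supported classes]\label{lem:prywes}
For $1\le k\le n-1$, the natural map $H^k_c(N)\to H^k(N)$ has rank at most $\binom nk$.
\end{lemma}

\begin{proof}
Let $\alpha_1,\dots,\alpha_q$, $q\ge1$, be closed $k$-forms with compact support whose classes in $H^k(N)$ are linearly independent. By duality there are closed $(n-k)$-forms $\beta_j$ with compact support such that $\int\alpha_i\wedge\beta_j=\delta_{ij}$. Fix a non-negative $n$-form $\omega$ with integral $1$ and compact support in $f(\R^n)$. Then
$$\alpha_i\wedge\beta_j=\delta_{ij}\omega+d\tau_{ij},$$
where the forms $\tau_{ij}$ have compact support. Let $U$ be a bounded smooth domain that contains all these supports, and let $A$ be the measure on $\R^n$ with density $(1_U\circ f)J_f$.

For a ball $B=B(a,r)$ with $A(B)>0$ let $f_B(x)=f(a+rx)$. If $\xi$ is one of the above forms and $l$ is its degree, we put $\xi^B=A(B)^{-l/n}f_B^*\xi$. Then
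\begin{equation}\label{eq:bdd}
\int_{B(0,8)}|\xi^B|^{n/l}\le C\,\frac{A(8B)}{A(B)}
\end{equation}
with $C$ independent of $B$, and
\begin{equation}\label{eq:wedge}
\alpha_i^B\wedge\beta_j^B=\delta_{ij}\omega^B+A(B)^{-1/n}d\tau_{ij}^B.
\end{equation}
We use the div-curl lemma \cite{IL}: if weakly closed $k$-forms and $(n-k)$-forms converge weakly in $L^{n/k}$ and $L^{n/(n-k)}$, respectively, then their wedge products converge in the sense of distributions to the wedge product of the limits.

Suppose first that $A(\R^n)<\infty$, and let $B=B(0,r)$ with $r\to\infty$. The forms $\alpha_1^B$, $\beta_1^B$, $\tau_{11}^B$ are bounded in the norms of \eqref{eq:bdd} and concentrate at the origin, so they tend weakly to $0$. By \eqref{eq:wedge}, $\omega^B\to0$ in the sense of distributions. But $\omega^B$ tends to a positive multiple of the Dirac measure. This contradiction shows that $A(\R^n)=\infty$.

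The measure $A$ is locally finite and has no atoms. By Rickman's Hunting Lemma for such measures \cite[Lemma~2.1]{BP}, there is a sequence of balls $B$ with $A(B)\to\infty$ and $A(8B)\lesssim A(B)$. Along a subsequence, $\alpha_i^B$ and $\beta_j^B$ have weak limits $\hat\alpha_i$ and $\hat\beta_j$ on $B(0,8)$. By \eqref{eq:bdd} and \eqref{eq:wedge}, $\omega^B$ has a distributional limit $\hat\omega$, and
$$\hat\alpha_i\wedge\hat\beta_j=\delta_{ij}\hat\omega.$$

To see that $\hat\omega\ne0$, let $w=h_B/r$, where $r$ is the radius of $B$. Then $\int_N|\nabla w|^n\lesssim1$ by \eqref{eq:energy}. By \eqref{eq:hmult} and the Poincar\'e inequality on $U$,
$$A(B)\le\int_Uw^n\le C\Big(\int_Nw^n\omega+1\Big)=C\Big(A(B)\int\psi^n\omega^B+1\Big),$$
where $C$ is independent of $B$. Hence $\int\psi^n\hat\omega>0$. At almost every point where $\hat\omega\ne0$, the values of $\hat\alpha_1,\dots,\hat\alpha_q$ are linearly independent in $\bigwedge^k\R^n$. So $q\le\binom nk$.
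\end{proof}

We can now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k\in\{1,2\}$. We claim that the kernel of $H_c^k(N)\to H^k(N)$ has dimension at most $q_2$. This is clear if $N$ is closed, so let $N$ be open.

Suppose that $\theta_1,\dots,\theta_q$, where $q>q_2$, are $(k-1)$-forms whose differentials have compact support and define linearly independent classes in $H_c^k(N)$. Choose a bounded domain $U$ that contains the supports of all the forms $d\theta_i$. By Lemma~\ref{lem:island}, the set $f^{-1}(U)$ has no bounded components. Let $W$ be the set given by Lemma~\ref{lem:cut}.

The forms $\theta_i$ are closed on $N\setminus\overline U$. Since $q>q_2$, some non-trivial linear combination $\theta$ of them vanishes near $\partial W$ if $k=1$, and is exact near $\partial W$ if $k=2$. In the second case we subtract from $\theta$ the differential of a smooth function on $N$, so that again $\theta=0$ near $\partial W$. This does not change $d\theta$. Now $1_W\theta$ is smooth and has compact support, and $d(1_W\theta)=d\theta$, because $d\theta$ is supported in $U\sub W$. So the class of $d\theta$ in $H_c^k(N)$ is zero. This contradiction proves the claim.

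By Lemma~\ref{lem:prywes} and Poincar\'e duality, we conclude that
\begin{equation}\label{eq:final}
b_{n-k}(N)=\dim H_c^k(N)\le\binom nk+q_2(n,K),\qquad k=1,2.
\end{equation}
The case $k=2$ is the theorem.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:four} and~\ref{cor:omit}]
If $n=4$, then $b_2(N)$ and $b_3(N)$ are bounded by \eqref{eq:final}. Moreover, $b_0(N)=1$, $b_4(N)\le1$, and $b_1(N)\le4$ by the theorem of Pankka and Rajala quoted in Section~\ref{sec:intro}. This proves Corollary~\ref{cor:four}. Corollary~\ref{cor:omit} follows from Theorem~\ref{thm:main} and the isomorphism $\check H^1(E)\cong H_{n-2}(\sn\setminus E)$.
\end{proof}

\end{document}
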